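# Polylogarithmic nearest neighbor search for all Wasserstein distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a near neighbor data structure for $n$ point sets of size $s$ under the $p$-Wasserstein distance, for every $1\le p\le\infty$. The approximation is polylogarithmic, the space and preprocessing time are $n^{1+\varepsilon}$, and the query time is $n^\varepsilon$, up to factors polynomial in the size of one input and in $\log n$. For $p>1$, the approximations previously available with such resources were polynomial in $s$, even in the plane. The result also covers persistence diagrams. The proof uses the relay mechanism by which Andoni, Naor and Neiman simulate networks inside Wasserstein space, and shows that Wasserstein space is locally a network flow problem.

## 1. The problem and the result

A *configuration* in a metric space $(X,\rho)$ is a multiset of $s$ points. For configurations $\mu=(x_i)$ and $\nu=(y_i)$, put
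$$W_p(\mu,\nu)=\min_{\pi\in S_s}\big\|(\rho(x_i,y_{\pi(i)}))_{i\le s}\big\|_p .$$
The cases $p=1,2,\infty$ are the earth mover, root-mean-square and bottleneck distances.

In the *$D$-approximate near neighbor problem* we preprocess $n$ configurations and a radius $r$. Given a query within distance $r$ of some stored configuration, we must return a stored configuration within distance $Dr$ of it. Using geometrically spaced radii then gives approximate nearest neighbors.

### Previous results

For $p=1$, logarithmic approximation in fixed dimension follows from embeddings into $\ell_1$ [Ch, IT]. In high dimension, Andoni, Indyk and Krauthgamer [AIK] obtained $O(\log^2s)$, and Jayaram, Waingarten and Zhang [JWZ] improved this to $\tilde O(\log s)$.

For $p>1$, Andoni, Naor and Neiman [ANN1] showed that $W_p$ over $\mathbb R^3$ contains the $1/p$-snowflake of every finite metric space almost isometrically. In a later paper on sketching $W_2$, they record that "there are no known non-trivial algorithms for nearest-neighbor search or sketching for this metric" [ANN2]. The best guarantees I know of are the following.

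* The inequalities $W_p\le W_1\le s^{1-1/p}W_p$, combined with [JWZ], give approximation $\tilde O(s^{1-1/p})$.
* Sorting-based (sliced) Euclidean embeddings of $W_2$ achieve distortion $\tilde O(s^2)$ and cannot do better than $\Omega(\sqrt s)$ [DWTLB].
* For persistence diagrams under the bottleneck distance, Fasy et al. [F+] obtain approximation $6$, with space exponential in $s$.

For no fixed $p>1$ do I know of an earlier $s^{o(1)}$-approximation with polynomial space and query time $n^{1-\Omega(1)}\mathrm{poly}(s)$, even in $\mathbb R^2$.

### What is new

We settle the nearest neighbor question of [ANN2]. We work in the real-RAM model, with floors, powers and sampling of standard random variables. Assume $n,s\ge4$.

**Theorem 1.** Let $p\in[1,\infty]$ and $\varepsilon\in(0,1)$. Consider $W_p$ on one of the following classes:

1. configurations in Euclidean $\mathbb R^d$, with $k=\min\{d,\log(ns)\}$;
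2. configurations in a given $N$-point metric space, with $k=\log(2N)$;
3. persistence diagrams with at most $s$ points, all finite, with $k=1$.

There is a randomized near neighbor data structure with approximation
$$D\le C\big(\varepsilon^{-1}k\log(s\log n)\big)^{C},$$
where $C$ is an absolute constant, independent of $p$. Space and preprocessing time are $n^{1+\varepsilon}\cdot\mathrm{poly}$, and query time is $n^\varepsilon\cdot\mathrm{poly}$. Here poly is a polynomial in $s,\log n,1/\varepsilon$, and $d$ or $N$. Each fixed query succeeds with probability at least $2/3$.

For fixed $d,p,\varepsilon$ with $p<\infty$, and $\log n\le\mathrm{poly}(s)$, the proof gives $D=\tilde O(\log^{12}s)$. I have not optimized the exponents. The theorem does not improve the case $p=1$. The structure is data-dependent, so it does not give an oblivious sketch.

### The idea

The mechanism of [ANN1] is a *relay*. If two measures share atoms $\gamma=\delta_{z_1}+\dots+\delta_{z_v}$, then shifting each atom to the next gives
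$$W_p(\delta_{z_0}+\gamma,\ \gamma+\delta_{z_{v+1}})^p\le\sum_{i=0}^{v}\rho(z_i,z_{i+1})^p. \tag{1}$$
Thus $W_p^p$ behaves like a linear path cost in a network formed by the shared mass. In [ANN1] this network is designed to encode a given metric. Here we read the network off the data. There are three steps.

* We define a Lipschitz *profile*, which records the relay mass available at each location and scale. Among configurations with close profiles, deciding whether $W_p$ is small reduces to a flow norm with lengths and capacities (Theorem 5).
* We show that every such flow norm has a randomized linear representation in $\ell_\infty$ with polylogarithmic loss (Theorem 7).
* We search in two stages, first by profile and then by flow norm. Two-stage data-dependent search follows the pattern of [AINR].

The main external input is the localization theorem for electrical flows [SRS], stated in Section 4.

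**Conventions.** Rescale so that $r=1$. If $p>p'=\log_2s$, then $W_p\le W_{p'}\le2W_p$. We therefore assume $1\le p\le\log_2s$ and write $W=W_p$.

We identify configurations with counting measures. We extend $W$ to finitely supported nonnegative measures of equal mass by minimizing over couplings, without normalizing the mass. It satisfies the triangle inequality, and
$$W(\alpha+\gamma,\beta+\gamma)\le W(\alpha,\beta),\qquad W(c\alpha,c\beta)=c^{1/p}W(\alpha,\beta).$$

## 2. Tent trees

Fix $B\ge2$ and an integer $J\ge1$, and put $r_j=B^j/s$. **From now on we replace $\rho$ by $\min\{\rho,r_J\}$.** This truncation is undone in Section 5.

A *tent tree with overlap $K$* is a rooted tree with levels $0,\dots,J$, the root being the only node at level $J$. A non-root node $Q$ has a parent $Q^+$ one level higher. A node $Q$ at level $j$ has a radius $r_Q=r_j$ and a function $g_Q:X\to[0,r_Q]$, with support $S_Q=\{g_Q>0\}$. The root has $g\equiv r_J$. We require:

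* **(T1)** $g_Q$ is $1$-Lipschitz, and $\operatorname{diam}S_Q\le Br_Q$.
* **(T2)** $g_{Q^+}=r_{Q^+}$ on $S_Q$.
* **(T3)** Each point lies in at most $K$ supports.
* **(T4)** Each $x\in X$ has a designated level-$0$ node $Q$ with $g_Q(x)=r_0$.

The *chain* of $x$ consists of its designated node and the ancestors of that node. By (T2), $g_Q(x)=r_Q$ along the chain.

**Lemma 2.** There are tent trees with the following parameters:

* $B=4(d+1)^2$ and $K=(d+1)J+1$ for $\mathbb R^d$;
* $B=\Theta(\log 2N)$ and $K=O(J\log 2N)$ for an $N$-point metric;
* $B=40$ and $K=4J+1$ for the ground space of persistence diagrams.

The nodes whose supports contain a given point, their values at that point, and their parents can be computed in polynomial time.

*Proof.* We construct the levels $j<J$ for the untruncated metric and attach level $J-1$ to the root. Truncation preserves (T1), since all the functions take values in $[0,r_J]$.

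*Euclidean space.* We use Chan's shifted grids [C]. At level $j$, take the open cubes of the $d+1$ grids of side $4(d+1)r_j$ shifted by $4ir_j(1,\dots,1)$, for $0\le i\le d$. The *depth* of $x$ in a cube is its $\ell_\infty$ distance to the complement. Put $g_Q=\min\{r_j,\text{depth in }Q\}$.

Each coordinate of $x$ is at distance less than $2r_j$ from the walls of at most one grid. Hence $x$ has depth at least $2r_j$ in some cube. This gives (T4). Choose $Q^+$ so that the center of $Q$ has depth at least $2r_{j+1}$ in it. Then (T1)–(T3) hold for any $B\ge4(d+1)^2$.

*Finite metrics.* Awerbuch and Peleg [AP] construct, in polynomial time, a cover by sets of diameter $O(r_j\log2N)$ with overlap $O(\log2N)$, such that each closed $2r_j$-ball lies in one of the sets. Use these sets at level $j$, with $g_Q(x)=\min\{r_j,\rho(x,X\setminus Q)\}$. Choose $B$ so that (T1) holds. Let $Q^+$ contain the $2r_{j+1}$-ball about some point of $Q$. Since $\operatorname{diam}Q\le r_{j+1}$, (T2) follows.

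*Diagrams.* Let $X$ be the open half-plane above the diagonal, together with a point $*$. Let $e(x)$ be the Euclidean distance to the diagonal, with $e(*)=0$. Put $\rho(x,*)=e(x)$ and $\rho(x,y)=\min\{|x-y|,e(x)+e(y)\}$. Pad each diagram to $s$ points with copies of $*$. The resulting $W_p$ is within an absolute constant factor of the usual diagram distance, because pairing two points that were matched to the diagonal costs at most $e(x)+e(y)$.

From the planar construction, keep the squares whose center is at least $10r_j$ above the diagonal. Their functions, extended by $0$ at $*$, satisfy $0\le g_Q\le e$, so they are $1$-Lipschitz for $\rho$. Add a node $*_j$ with function $\min\{r_j,(20r_j-e)_+\}$ and parent $*_{j+1}$. This function equals $r_j$ at $*$ and at all points of $X$ in discarded squares. So $*_j$ can replace any discarded square as a designated node or parent. ∎

## 3. Wasserstein space is locally a network

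Define the *profile* of $\mu=(x_i)$ and the profile distance by
$$h_Q(\mu)=\Big(\sum_i g_Q(x_i)^p\Big)^{1/p},\qquad \Delta(\mu,\nu)=\Big(\sum_Q|h_Q(\mu)-h_Q(\nu)|^p\Big)^{1/p}.$$
A profile has at most $sK$ nonzero coordinates. For an optimal matching $x_i\mapsto y_i$, Minkowski's inequality, (T1) and (T3) give
$$\Delta^p\le\sum_i\sum_Q|g_Q(x_i)-g_Q(y_i)|^p\le2KW^p.$$
In particular,
$$\Delta\le2KW. \tag{2}$$

Fix $\delta\ge1$, and set
$$\theta=3pB\delta,\qquad t=8B^2\theta .$$

The first lemma says that configurations with close profiles can supply each other with relay mass.

**Lemma 3.** Let $\mu=(x_i)$ and $\sigma=(a_l)$ satisfy $\Delta(\mu,\sigma)\le\delta$.

(a) There are nodes $Q_i$ in the chain of $x_i$, and numbers $\kappa_{il}\ge0$, such that
$$\sum_l\kappa_{il}=1,\qquad \sum_i\kappa_{il}\le2K,\qquad \kappa_{il}>0\Rightarrow a_l\in S_{Q_i},\qquad \sum_i r_{Q_i}^p\le\theta^p.$$

(b) For every measure $0\le\gamma\le c\sigma$ there is a measure $0\le\gamma'\le2Kc\mu$ of the same mass with $W(\gamma,\gamma')\le c^{1/p}B\theta$.

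*Proof.* Call $Q$ *good* if $h_Q(\mu)^p\le2h_Q(\sigma)^p$, and *bad* otherwise. The root is good. Let $Q_i$ be the lowest good node in the chain of $x_i$. Then $h_{Q_i}(\sigma)>0$, and we put
$$\kappa_{il}=g_{Q_i}(a_l)^p/h_{Q_i}(\sigma)^p.$$
A node $Q$ lies in the chains of at most $h_Q(\mu)^p/r_Q^p$ of the $x_i$. So a good node contributes at most $2$ to $\sum_i\kappa_{il}$, and it contributes only if $a_l\in S_Q$. This proves the first three assertions of (a).

For bad $Q$ we have $h_Q(\mu)\le2p|h_Q(\mu)-h_Q(\sigma)|$, because $1-2^{-1/p}\ge1/(2p)$. Each $Q_i$ is either at level $0$ or is the parent of a bad node in the chain of $x_i$. Therefore
$$\sum_i r_{Q_i}^p\le sr_0^p+B^p\sum_{Q\text{ bad}}h_Q(\mu)^p\le1+(2pB\delta)^p\le\theta^p.$$

For (b), apply (a) with $\mu$ and $\sigma$ exchanged, and move $\gamma$ by the resulting stochastic matrix. Mass assigned to a node $Q$ stays in $S_Q$, so it moves a distance of at most $Br_Q$. ∎

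The next lemma limits what relays can save when the relay mass is dominated by the measures themselves. It is related in spirit to the comparison of $W_2$ with weighted $\dot H^{-1}$ norms [P].

**Lemma 4.** Let $M$ be a positive integer, $0\le\gamma_0\le M\mu$ and $0\le\gamma_1\le M\nu$. Then
$$W(\mu,\nu)\le(M+1)^{1-1/p}\big[W(\mu+\gamma_0,\nu+\gamma_0)+W(\mu+\gamma_1,\nu+\gamma_1)\big].$$

*Proof.* Put $c=1/(2M+2)$ and $\mu_u=(1-u)\mu+u\nu$. For $u\le1/2$ we have $\mu_u\ge\mu/2\ge c(\mu+\gamma_0)$. Replacing this part of $\mu_u$ by $c(\nu+\gamma_0)$ produces $\mu_{u+c}$. Hence
$$W(\mu_u,\mu_{u+c})\le c^{1/p}W(\mu+\gamma_0,\nu+\gamma_0).$$
Starting from $\mu$, we reach $\mu_{1/2}$ in $M+1$ such steps. Do the same from $\nu$, using $\gamma_1$. ∎

### The network of a configuration

Fix $\sigma=(a_l)$. Call $Q$ *active* if $S_Q$ contains a point of $\sigma$. The active nodes form a subtree that contains the root and has at most $sK$ nodes.

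The network $G_\sigma$ has as its vertices the active nodes and one *hub* for each index $l\le s$. It has two kinds of edges:

* a *tree edge* $QQ^+$ for each active non-root $Q$, of length $\ell_e=(r_Q/t)^p$;
* a *relay edge* from hub $l$ to $Q$ whenever $a_l\in S_Q$, of length $\ell_e=(r_Q/t)^p$ and capacity $2K$.

Write $\partial f$ for the divergence of a flow $f$. For a demand $b$ with sum zero, define the norm
$$\|b\|_\sigma=\min_{\partial f=b}\Big(\sum_e\ell_e|f_e|+\max_{e\text{ relay}}\frac{|f_e|}{2K}\Big).$$
Let $\hat x$ be the lowest active node in the chain of $x$. Let $\hat\mu$ be the image of $\mu$ under $x\mapsto\hat x$.

**Theorem 5.** Suppose $\Delta(\mu,\sigma)\le\delta$.

(a) If $W(\mu,\nu)\le1$, then $\|\hat\mu-\hat\nu\|_\sigma\le2$.

(b) If $\Delta(\nu,\sigma)\le\delta$ and $\|\hat\mu-\hat\nu\|_\sigma\le L$ for a positive integer $L$, then
$$W(\mu,\nu)\le288\,pB^5K^3\delta L.$$

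*Proof.* Take $Q_i$ and $\kappa$ from Lemma 3(a). Each $Q_i$ is active.

(a) Let $x_i\mapsto y_i$ be an optimal matching, and put $\rho_i=\rho(x_i,y_i)$. Let $Q_i'$ be the lowest node in the chain of $y_i$ whose radius exceeds $\rho_i+Br_{Q_i}$, or the root if there is none. By (T1), $S_{Q_i}\subseteq S_{Q_i'}$, so $Q_i'$ is active. Since $Q_i'$ is not at level $0$, both $r_{Q_i}$ and $r_{Q_i'}$ are at most
$$u_i=B(\rho_i+Br_{Q_i}).$$

Send $\kappa_{il}$ units from $\hat x_i$ up the tree to $Q_i$, through hub $l$ to $Q_i'$, and down the tree to $\hat y_i$. Each of the two relay edges has length at most $(u_i/t)^p$. So does each of the two tree portions, by summing a geometric series. Since $\|u\|_p\le B(1+B\theta)\le t/4$, the total cost is at most $4^{1-p}\le1$.

At most $2K$ units pass through each hub. So the net flow on each relay edge is at most $2K$ in absolute value.

(b) Take a flow $f$ attaining the norm. Decompose it into simple paths, discarding cycles, and add one-vertex paths for the common mass of $\hat\mu$ and $\hat\nu$. After splitting paths if necessary, we obtain paths $P$ with weights $w_P$ such that:

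* each $P$ is labelled by a pair $(i,j)$ and runs from $\hat x_i$ to $\hat y_j$;
* each index $i$, and each index $j$, has total weight $1$;
* $\sum_{P\ni e}w_P\le|f_e|$ for every edge $e$.

For such a path put $z_0=x_i$ and $z_{v+1}=y_j$, where $z_1,\dots,z_v$ are the locations of the hubs it visits, in order. Let $\gamma=\sum_Pw_P(\delta_{z_1}+\dots+\delta_{z_v})$.

The hubs cut $P$ into edge-disjoint portions, one for each consecutive pair $z,z'$ in this list. Let $Q$ be the highest tree node in a portion. By (T2), $z,z'\in S_Q$, so $\rho(z,z')\le Br_Q$.

Unless $P$ has only one vertex, the portion contains a relay edge at $Q$ or a tree edge joining $Q$ to a child. Its length is then at least $(r_Q/(Bt))^p$. Consequently $\rho(z,z')^p$ is at most $(B^2t)^p$ times the length of the portion. If $P$ has only one vertex, then $\rho(x_i,y_j)\le Br_{\hat x_i}\le Br_{Q_i}$.

Now perform the relay (1) along every path, with weight $w_P$. This gives
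$$W(\mu+\gamma,\nu+\gamma)^p\le(B^2t)^pL+(B\theta)^p\le2L(B^2t)^p.$$

A hub has at most $K$ edges, each carrying at most $2KL$ units, and a path through the hub uses two of them. Hence $\gamma\le K^2L\sigma$. Put $M=2K^3L$. Lemma 3(b) gives $\gamma_0\le M\mu$ and $\gamma_1\le M\nu$, each within distance $M^{1/p}B\theta$ of $\gamma$. For $a=0,1$ the triangle inequality yields
$$W(\mu+\gamma_a,\nu+\gamma_a)\le M^{1/p}(B^2t+2B\theta)\le2M^{1/p}B^2t.$$
By Lemma 4, $W(\mu,\nu)\le4(M+1)B^2t\le288\,pB^5K^3\delta L$. ∎

## 4. Random maps into $\ell_\infty$

A *$\Gamma$-test* for a pseudometric $\operatorname{dist}$ is a random map $\Phi$ into a finite-dimensional $\ell_\infty$ such that, for all $x,y$ and all $\tau>0$,
$$\Pr\big[\|\Phi x-\Phi y\|_\infty>\tau\big]\le\frac{\operatorname{dist}(x,y)}\tau,\qquad
\Pr\Big[\|\Phi x-\Phi y\|_\infty<\frac{\operatorname{dist}(x,y)}\Gamma\Big]\le\frac12 .$$
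Both of our tests end with a random rescaling of coordinates, a device used for nearest neighbor search in [ANNRW].

**Lemma 6.** The pseudometric $\Delta$ has a $2$-test of dimension $8(sK)^2$.

*Proof.* Give each node $Q$ an independent standard exponential variable $X_Q$ and an independent uniform bucket among $8(sK)^2$. The coordinate of $\Phi\mu$ for a bucket is the maximum of $h_Q(\mu)X_Q^{-1/p}$ over that bucket, or $0$ if the bucket is empty.

Write $\Delta=\Delta(\mu,\nu)$, which we may assume is positive. Then
$$\|\Phi\mu-\Phi\nu\|_\infty\le Y:=\max_Q|h_Q(\mu)-h_Q(\nu)|X_Q^{-1/p}.$$
Equality holds unless two of the at most $2sK$ relevant nodes share a bucket, which has probability at most $1/4$. Also $\Pr[Y\le\tau]=\exp(-(\Delta/\tau)^p)$. Hence $\Pr[Y>\tau]\le\Delta/\tau$ and $\Pr[Y<\Delta/2]\le e^{-2}<1/4$. ∎

In an implementation, the random choices for a node are generated when first needed and then stored.

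Now consider a connected graph with $m\ge2$ edges, partitioned as $E=E_1\sqcup E_\infty$. The edges of $E_1$ have lengths $\ell_e>0$, and those of $E_\infty$ have capacities $c_e>0$. Put
$$\|b\|=\min_{\partial f=b}\Big(\sum_{e\in E_1}\ell_e|f_e|+\max_{e\in E_\infty}\frac{|f_e|}{c_e}\Big). \tag{3}$$
Subdividing each relay edge into one edge of each type puts $\|\cdot\|_\sigma$ in this form, with $m\le3sK$.

**Theorem 7.** The norm (3) has a linear $O(\log^8m)$-test of dimension $O(m\log m)$, which can be sampled in time $\mathrm{poly}(m)$.

We use the following theorem of Schild, Rao and Srivastava.

**Localization theorem [SRS].** For a graph with arbitrary positive conductances, let $\mathsf C$ be the diagonal conductance matrix and $\mathsf B$ the edge–vertex incidence matrix. Let
$$\Pi=\mathsf C^{1/2}\mathsf B(\mathsf B^T\mathsf C\mathsf B)^+\mathsf B^T\mathsf C^{1/2}.$$
Then the entrywise absolute value $|\Pi|$ has spectral norm $O(\log^2|V|)$.

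Here $\Pi$ is the orthogonal projection onto $(\mathsf C^{-1/2}\ker\partial)^\perp$. So the theorem applies to every positive diagonal rescaling of the cycle space. Combining it with multiplicative weights, as in Step 3 below, is an idea of Goranci et al. [G+], who used it for oblivious routing. Step 2 is what lets us handle lengths and capacities together.

*Proof of Theorem 7.*

**Step 1: a modified norm.** Fix a probability vector $q$ on $E$ with all $q_e\ge1/(2m)$. Represent a flow $f$ by the vector $\xi$ with
$$\xi_e=\ell_ef_e/\sqrt{q_e}\quad(e\in E_1),\qquad \xi_e=\sqrt{q_e}\,f_e/c_e\quad(e\in E_\infty).$$
Let $Z$ be the cycle space in these coordinates. Let $P_1,P_\infty$ be the coordinate projections onto $E_1,E_\infty$, and put $H=\lceil\log_2(2m)\rceil$. For $0\le j\le H$, set $\Lambda_j=2^{-j}P_1+P_\infty$, and let $\Pi_j$ be the orthogonal projection onto $(\Lambda_jZ)^\perp$.

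The matrix $A=I+\sum_j|\Pi_j|$ is symmetric and entrywise nonnegative. By localization, $\|A\|\le\lambda/2$ for some $\lambda=O(\log^3m)$ that does not depend on $q$. Define
$$z=(I-A/\lambda)^{-1}\sqrt q=\sum_{i\ge0}(A/\lambda)^i\sqrt q .$$
Then $\|z\|_2\le2$, and coordinatewise $z\ge\sqrt q$ and $Az\le\lambda z$. Introduce the norms
$$[v]_1=\sum_ez_e|v_e|,\qquad [v]_\infty=\max_e|v_e|/z_e .$$
Since $A$ is symmetric and $Az\le\lambda z$, both $\Pi_j$ and $I-\Pi_j$ have operator norm at most $\lambda$ in each of them. Moreover,
$$[v]_1\le4[v]_\infty,\qquad [v]_\infty\le2m[v]_1. \tag{4}$$

Put $\beta_e=z_e/\sqrt{q_e}\ge1$, and define
$$\|b\|_{(q)}=\min_{\partial f=b}\big([P_1\xi]_1+[P_\infty\xi]_\infty\big)
=\min_{\partial f=b}\Big(\sum_{E_1}\beta_e\ell_e|f_e|+\max_{E_\infty}\frac{|f_e|}{\beta_ec_e}\Big).$$

**Step 2: electrical flows determine the modified norm.** Let $\xi$ represent a flow with divergence $b$. The vectors $v_j=\Pi_j\Lambda_j\xi$ depend only on $b$, and they do so linearly. Put
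$$F=\max_{0\le j\le H}\ \min_{v_j=v_j'+v_j''}\big(2^j[v_j']_1+[v_j'']_\infty\big).$$
We claim that
$$\frac{\|b\|_{(q)}}{4\lambda H}\le F\le\lambda\|b\|_{(q)}. \tag{5}$$

For the upper bound, take an optimal $\xi$ and use $v_j'=2^{-j}\Pi_jP_1\xi$ and $v_j''=\Pi_jP_\infty\xi$.

For the lower bound, consider the electrical flows $\varphi_j=\Lambda_j^{-1}v_j\in\xi+Z$. Since $\Pi_j\Lambda_j\varphi_{j+1}=v_j$, we have
$$\Lambda_j(\varphi_{j+1}-\varphi_j)=(I-\Pi_j)\Lambda_j\varphi_{j+1}=(I-\Pi_j)(2P_1+P_\infty)v_{j+1}.$$
The vector $(\frac12P_1+P_\infty)v_{j+1}=\Lambda_j^{-1}\Lambda_{j+1}v_{j+1}$ is orthogonal to $\Lambda_jZ$, so $I-\Pi_j$ annihilates it. Subtracting it gives
$$\varphi_{j+1}-\varphi_j=U_jv_{j+1},\qquad U_j=\tfrac32\Lambda_j^{-1}(I-\Pi_j)P_1 .$$
The range of $U_j$ lies in $Z$. Take optimal splittings $v_j=v_j'+v_j''$. Telescoping shows that
$$\zeta:=\varphi_0+\sum_{j<H}U_jv_{j+1}'=\varphi_H-\sum_{j<H}U_jv_{j+1}'' ,$$
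and $\zeta\in\xi+Z$.

We estimate $\zeta$ on $E_1$ by the first expression and on $E_\infty$ by the second. By (4), $[v_0]_1\le4F$ and $[v_H]_\infty\le F$. Also $\varphi_0=v_0$ and $P_\infty\varphi_H=P_\infty v_H$. Therefore
$$[P_1\zeta]_1\le4F+\sum_{j<H}\tfrac32\,2^j\lambda\,2^{-j-1}F,\qquad [P_\infty\zeta]_\infty\le F+\tfrac32\lambda HF.$$
The sum is at most $(5+\frac94\lambda H)F\le4\lambda HF$, since $\lambda,H\ge2$. This proves (5).

**Step 3: choosing $q$.** For every admissible $q$,
$$\sum_eq_e\beta_e=\langle z,\sqrt q\rangle\le2,$$
and hence $\beta_e\le4m$.

Start with weights $w_e=1$ and run $T=\lceil4m\ln m\rceil$ rounds. In each round put
$$q_e=\frac{w_e}{2\sum_{e'}w_{e'}}+\frac1{2m},$$
compute $\beta$, and multiply each $w_e$ by $1+\beta_e/(4m)$. The total weight grows by a factor of at most $1+1/m$ per round.

Let $q$ be the vector from a uniformly random round. Since $1+x\ge2^x$ on $[0,1]$, the final weights give $2^{T\,\mathbb E\beta_e/(4m)}\le me^{T/m}$. So $\mathbb E\beta_e\le5/\ln2<8$ for every $e$. Evaluating $\|b\|_{(q)}$ on a minimizer of (3) now gives $\mathbb E\|b\|_{(q)}\le8\|b\|$.

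For the other direction, duality provides a vector $\psi$, independent of $q$, with $\langle\psi,f\rangle=\|b\|$ whenever $\partial f=b$, and with
$$|\psi_e|\le\ell_e\ \text{ on }E_1,\qquad \sum_{E_\infty}c_e|\psi_e|\le1 .$$
It follows that
$$\|b\|\le\max\Big\{1,\sum_{E_\infty}\beta_ec_e|\psi_e|\Big\}\,\|b\|_{(q)}.$$
By Markov's inequality, the maximum is at most $32$ with probability at least $3/4$. Together with (5),
$$\mathbb EF\le8\lambda\|b\|,\qquad \Pr\Big[F\ge\frac{\|b\|}{128\lambda H}\Big]\ge\frac34. \tag{6}$$

**Step 4: the test.** Take independent standard exponential variables $X_{je}$, and map $b$ linearly to the vector with coordinates
$$\frac{v_j(e)}{z_e+2^{-j}X_{je}/z_e}\qquad(0\le j\le H,\ e\in E).$$
Assume $b\ne0$, and let $Y$ be the $\ell_\infty$ norm of this vector. Then
$$\Pr[Y\le\tau\mid q]=e^{-S(\tau)/\tau},\qquad S(\tau)=\sum_j2^j\sum_ez_e\big(|v_j(e)|-\tau z_e\big)_+ .$$

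If $F\le\tau$, then $(|v_j(e)|-\tau z_e)_+\le|v_j'(e)|$, so $S(\tau)\le(H+1)F$. Hence
$$\Pr[Y>\tau\mid q]\le(H+1)F/\tau.$$
This bound is trivially true when $F>\tau$.

Conversely, truncating each $v_j(e)$ at $\pm\tau z_e$ shows that $F\le\tau+S(\tau)$. Taking $\tau=F/3$ gives $\Pr[Y\le F/3\mid q]\le e^{-2}<1/4$.

Divide the map by $8\lambda(H+1)$. By (6), the result is a $\Gamma$-test with $\Gamma=3072\lambda^2H(H+1)=O(\log^8m)$. ∎

## 5. The data structure

We need Indyk's $\ell_\infty$ data structure [I] in a form that returns groups of points. We include its proof.

**Lemma 8.** Let $P$ be a multiset of at most $n$ points of $\ell_\infty^m$, and let $0<\eta\le1$. In time $|P|^{1+\eta}\mathrm{poly}(m,\log n,1/\eta)$ one can construct subsets of $P$, called *groups*, with these properties.

* Their total size is at most $|P|^{1+\eta}$.
* Each has diameter $O(\eta^{-1}\log\log(4m))$.
* Given any query point, in time $O(m\log n)$ one can name $O(\log n)$ groups whose union contains every point of $P$ within distance $1$ of the query.

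*Proof.* Let $j_0$ be the least integer with $(1+\eta)^{j_0}\ge\log_2(4m)$. Let $c$ be a coordinatewise median of the current set. For each of the $2m$ functions $u(x)=\pm(x_i-c_i)$, let $\alpha_j$ be the fraction of points with $u>2j$. Thus $\alpha_0\le1/2$.

Suppose that $\alpha_{j+1}\ge\max\{\alpha_j^{1+\eta},1/(4m)\}$ for some $u$ and some $j<j_0$. Recurse on the two overlapping sets $\{u\le2j+2\}$ and $\{u>2j\}$. A query enters the first if its $u$-value is at most $2j+1$, and the second otherwise. No point within distance $1$ is lost. The relative sizes of the two sets are at most $1-1/(4m)$, and
$$(1-\alpha_{j+1})^{1+\eta}+\alpha_j^{1+\eta}\le1.$$

If there is no such $u$ and $j$, induction gives $\alpha_j\le\max\{2^{-(1+\eta)^j},1/(4m)\}$ for every $u$ and all $j\le j_0$. So at least half of the points are within $2j_0$ of $c$. Make these points a group, report it to every query that reaches this node, and recurse on the rest.

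The size bound follows by induction. The depth is $O(m\log n)$, and the second case occurs $O(\log n)$ times along any branch. ∎

**Lemma 9.** Suppose $\operatorname{dist}$ has a $\Gamma$-test of dimension $m$. Let $|P|\le n$ and $0<\eta\le1/4$. There is a randomized structure with groups of total size $O(n^{9\eta}|P|)$ that returns $O(n^{8\eta}\log n)$ groups for each query. For a fixed query $y$ and a fixed $x\in P$ with $\operatorname{dist}(x,y)\le1$, with probability at least $0.9$:

* some returned group contains $x$; and
* every group has $\operatorname{dist}$-diameter $O(\Gamma\eta^{-2}\log\log(4m\log n))$.

Preprocessing takes time $n^{9\eta}|P|$ and a query takes time $n^{8\eta}$, up to factors polynomial in $m,\log n,1/\eta$ and the cost of sampling and evaluating a test.

*Proof.* Put $T=\lceil2\log_2(80n^2)\rceil$ and $R=\lceil3\cdot4^{\eta T}\rceil=O(n^{8\eta})$. Concatenate $T$ independent tests, multiply by $\eta$, and apply Lemma 8 to the image of $P$. Let $a$ be the diameter bound from that lemma. Build $R$ independent copies of this structure, and query all of them.

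In one copy, the images of $x$ and $y$ are within distance $1$ with probability at least $(1-\eta)^T\ge4^{-\eta T}$. So this happens in some copy with probability at least $1-e^{-3}>0.95$.

A pair of points of $P$ at distance greater than $\Gamma a/\eta$ has images within distance $a$ in a given copy with probability at most $2^{-T}$. The union bound over pairs and copies is $n^2R2^{-T}\le4n^22^{-T/2}\le0.05$. ∎

### Proof of Theorem 1

In the Euclidean case, if $d$ exceeds a large constant times $\log(ns)$, first apply a Johnson–Lindenstrauss projection [JL] to dimension $O(\log(ns))$. With probability $0.99$ it preserves, within a factor of $2$, all distances among the $(n+1)s$ points of the data and a fixed query. It then preserves $W$ among these configurations within the same factor.

In all three cases, Lemma 2 now gives a tent tree with $B=O(k^2)$ and $K=O(kJ)$. We choose $J$ at the end. Put $\eta=\varepsilon/18$ and $\omega=\log\log(4sK\log n)$.

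**Preprocessing.** Apply Lemma 9 to the dataset with the pseudometric $\Delta/(2K)$, using Lemma 6. The resulting *outer groups* come with the $\Delta$-diameter bound
$$\delta=O(K\varepsilon^{-2}\omega).$$
Use this value of $\delta$ in Section 3.

In each outer group choose a member $\sigma$ and build $G_\sigma$. With fresh randomness, apply Lemma 9 to that group with the pseudometric $\frac12\|\hat\mu-\hat\nu\|_\sigma$, using Theorem 7. The resulting *inner groups* come with a $\|\cdot\|_\sigma$-diameter bound, which we round up to an integer
$$L=O(\varepsilon^{-2}\omega\log^8(sK)).$$
Store one representative of each inner group.

**Query.** Given $\nu$, query the outer structure. Then query the inner structure of each returned outer group. Compute $W$ from $\nu$ to each returned representative by minimum-cost matching, and output the closest.

**Resources.** The outer groups have total size $O(n^{1+9\eta})$. So space and preprocessing time are $n^{1+18\eta}\mathrm{poly}=n^{1+\varepsilon}\mathrm{poly}$. The query time is $n^{16\eta}\mathrm{poly}$.

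**Correctness.** Suppose a stored $\mu$ has $W(\mu,\nu)\le1$. By (2) and Lemma 9, with probability at least $0.9$ some returned outer group contains $\mu$ and has $\Delta$-diameter at most $\delta$. Condition on the outer structure, fix such a group, and let $\sigma$ be its chosen member.

By Theorem 5(a), $\frac12\|\hat\mu-\hat\nu\|_\sigma\le1$. So, with conditional probability at least $0.9$, some returned inner group contains $\mu$ and has diameter at most $L$. Its representative $\mu'$ satisfies $\Delta(\mu',\sigma)\le\delta$ and $\|\hat\mu-\hat\mu'\|_\sigma\le L$. By Theorem 5(b),
$$W(\nu,\mu')\le D_0:=1+288\,pB^5K^3\delta L=O\big(pB^5K^4\varepsilon^{-4}\omega^2\log^8(sK)\big).$$
The overall success probability is at least $0.81-0.01>2/3$.

**Removing the truncation.** In Lemma 2 we always have $K=O(BJ)$. So $D_0$ is polynomial in $B$ and $J$, while $r_J=B^J/s$. Taking $J$ to be a sufficiently large absolute constant times $\log(\varepsilon^{-1}s\log n)$ therefore ensures $r_J>D_0$.

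A matching whose truncated distances have $\ell_p$ norm at most $D_0$ uses no truncated distance. Hence the bound $D_0$ also holds in the untruncated metric.

Finally, $p\le\log_2s$, and the initial reductions lose only constant factors. This gives $D\le C(\varepsilon^{-1}k\log(s\log n))^C$. ∎
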